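# From matrix refactorization to arctic curves: the Aztec diamond with non-periodic and random weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chhita and Duits showed that the domino shuffle acts on arbitrary edge weights as a matrix refactorization. Under boundedness and decay assumptions they deduced a correlation formula, but not one suited to asymptotics. We remove those assumptions and show that the refactorization also governs the random growth of the frozen corners. This gives an arctic curve theorem, with exact large deviation rates, that needs no periodicity. We apply it to independent Gamma weights. The arctic curve is explicit in polygamma functions, and it has cubic contact with three sides of the diamond.

## 1. Setting and results

The Aztec diamond of order $n$ consists of *cells* $(i,j)$, $0\le i,j<n$. Each cell is a square standing on a vertex, with black left and right vertices and white top and bottom vertices. Horizontally or vertically adjacent cells share a vertex. The NW side of the cell $(i,j)$ has weight $a_{ij}>0$, the SW side has weight $b_{ij}>0$, and the other sides have weight $1$. Every positive weighting is gauge equivalent to one of these. A perfect matching is sampled with probability proportional to its weight.

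Fix a corner $c\in\{\mathrm{NE,NW,SW,SE}\}$. The *near* side of a cell is the side facing $c$, and the *far* side is the opposite one. A cell is in the *polar region* of $c$ if all cells in the rectangle between it and the corner have their near side in the matching.

### Previous results

* Chhita and Duits [CD, Cor. 5.5] proved that the shuffle and the refactorization act identically on face weights. They obtained the correlation kernel as a limit over an auxiliary size [CD, Thm. 6.9]. They assume that $a+b$ is bounded above and below and that products of $a/b$ along columns decay exponentially. They note that the formula is not ready for asymptotic analysis.
* Boutillier and de Tilière [BT] gave a contour integral for the inverse Kasteleyn matrix for all weights, once these are rewritten as Fock weights on a Riemann surface. Berggren, Borodin and George [BBG] extended it to other graphs.
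* Arctic curves are known for constant weights [JPS], and for periodic weights and Fock weights on a fixed surface [BB, BT, BoB, BBG]. Random weights that repeat along rows or columns are treated in [BPZ, MT].
* For independent Gamma weights, Duits and Van Peski [DV] computed the free energy, matched certain marginals with polymers, and located the four turning points on the sides.

To my knowledge, the arctic curve was not known for this or any other dimer model with i.i.d. disorder in both directions.

### The flow and its linear systems

Write $x=(i,j,k)\in\mathbb Z^3$, with unit vectors $e_1,e_2,e_3$, and call $t=j+k+1$ the *level* of $x$. Given positive weights on $\mathbb Z^2$, put $a(i,j,-j)=a_{ij}$ and $b(i,j,-j)=b_{ij}$. Extend them to $\mathbb Z^3$ by

$$\frac{a(x-e_2)}{a(x)}=\frac{b(x-e_3)}{b(x)}=\frac{\Delta(x+e_1)}{\Delta(x)},\qquad \Delta=a+b.\tag{1}$$

This is the refactorization map of [CD], with one index shifted. It implies $a(x-e_2)+b(x-e_3)=\Delta(x+e_1)$, so it can be solved uniquely and positively in both directions.

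Let $D_n=\{x: j,k\ge0,\ j+k=n-1,\ 0\le i<n\}$. We regard each translate of $D_n$ as a weighted diamond. The original diamond is $D_n-(n-1)e_3$. The cell $x$ has black vertices labelled $x$ (left) and $x+e_1$ (right), and white vertices labelled $x+e_2$ (top) and $x+e_3$ (bottom). The Kasteleyn matrix $K$ has sign $-1$ on SE sides and $+1$ on the others.

All our results come from the two linear systems

$$\chi(x-e_3)=\chi(x+e_1)+a(x)\chi(x),\qquad \chi(x-e_2)=\chi(x+e_1)-b(x)\chi(x),\tag{2}$$

$$\phi(y+e_3)=\phi(y-e_1)+a(y-e_2)\phi(y),\qquad \phi(y+e_2)=\phi(y-e_1)-b(y-e_3)\phi(y).\tag{3}$$

### An exact formula without assumptions

For $m\ge1$, let $\phi_m$ solve (3) on $\{j\ge m,k\ge0\}$ with $\phi_m(i,m,0)=1_{i=0}$. Let $\phi_{-m}$ solve it on $\{j\ge0,k\ge m\}$ with $\phi_{-m}(i,0,m)=1_{i=0}$. Let $\chi_{\pm m}$ satisfy (2) at every point of $\bigcup_nD_n$, with boundary values, for $j,k\ge 0$,

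$$\chi_m(0,j,-1)=1_{j=m-1},\quad \chi_m(\cdot,-1,k)=0,\qquad \chi_{-m}(0,-1,k)=1_{k=m-1},\quad\chi_{-m}(\cdot,j,-1)=0.$$

**Theorem 1.** *For all positive weights these functions exist and are unique. For a black vertex $x=(i,j,k)$ and a white vertex $y=(i',j',k')$ of $D_n$,*

$$K^{-1}(y,x)=1_{j'>j}\sum_{m=1}^{j+1}\phi_m(y)\chi_m(x)-1_{j'\le j}\sum_{m=1}^{k+1}\phi_{-m}(y)\chi_{-m}(x).$$

Thus the refactorization gives all correlations by finite sums, with no hypothesis and no limit. This part is elementary. The main advance is the pair of asymptotic theorems below.

### An arctic curve theorem without periodicity

For a corner $c$, put $X=i$ if $c$ is western and $X=j+k-i$ if it is eastern. Put $Y=k$ if $c$ is northern and $Y=j$ if it is southern. We identify $x$ with $(z,t)$, where $z=(X,Y)$. Then $D_n=\{0,\dots,n-1\}^2\times\{n\}$, with corner cell $z=0$. Inequalities between vectors are coordinatewise.

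A function on $\mathbb Z^3$ has *type $c$* if it is nowhere zero and has sign $\epsilon_1^i\epsilon_2^j\epsilon_3^k$, as in the table. The last row is used in Theorem 3.

| $c$ | NE | NW | SW | SE |
|---|---|---|---|---|
| $(\epsilon_1,\epsilon_2,\epsilon_3)$ | $(-,-,-)$ | $(-,-,+)$ | $(+,-,+)$ | $(+,+,+)$ |
| $J_c$ | $(-\infty,-\alpha)$ | $(-\alpha,0)$ | $(0,\beta)$ | $(\beta,\infty)$ |

Call the weights *regular at $c$* if there are $C^2$ functions $A,B,C$ on an open interval $J$ with the following two properties. Here $\ell_s(z,t)=A(s)X+B(s)Y-C(s)t$.

* **(R1)** $A',B',C'>0$, the derivative of $B'/A'$ never vanishes, and $C'/(A'+B')\to0$ at both ends of $J$.
* **(R2)** For each $s$ in a dense set $J_0\subset J$, systems (2) and (3) have solutions $\chi^s,\phi^s$ of type $c$ on $\mathbb Z^3$ with
$$\log|\chi^s(x)|=-\ell_s(x)+o(|x|),\qquad \log|\phi^s(x)|=\ell_s(x)+o(|x|).$$

For $w\in\mathbb R^2$ define

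$$S(s;w)=\ell_s(w,1),\qquad I(w)=\sup_{s_1\le s_2}\,[S(s_1;w)-S(s_2;w)],\qquad F=\{I>0\}.$$

Primes on $S$ denote $s$-derivatives. The set $F$ is open, and consists of the $w$ with $S'(s;w)<0$ for some $s$. By (R1), the linear equations $S'(s;w)=S''(s;w)=0$ have a unique solution $w(s)$.

**Theorem 2.** *Let the weights be regular at $c$. Take translates of $D_n$ within distance $O(n)$ of the origin. In each, take a cell at position $nw+o(n)$ relative to the corner cell, where $w\in(0,1)^2$. Let $Q_n$ be the probability that this cell is not in the polar region of $c$.*

1. *$\frac1n\log Q_n\to-I(w)$.*
2. *If $w\notin\overline F$, then $Q_n\to1$ exponentially fast.*
3. *Inside $(0,1)^2$, the boundary of $F$ coincides with the curve $\{w(s):s\in J\}$.*

Polar regions are Young diagrams, so a finite covering argument makes this uniform. With probability exponentially close to one, the rescaled polar region contains any given compact subset of $F\cap(0,1)^2$ and avoids any given compact subset of $(0,1)^2\setminus\overline F$.

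### Independent Gamma weights

Let $\Psi_0=\Gamma'/\Gamma$ and $\Psi_1=\Psi_0'$. In the coordinates $(\xi,\eta)=(i/n,j/n)$, set

$$\Sigma(s;\xi,\eta)=-\xi\,\Psi_0(|s|)+\eta\,\Psi_0(|s-\beta|)+(1-\eta)\,\Psi_0(|s+\alpha|).$$

**Theorem 3.** *Let $\alpha,\beta>0$, and let $a_{ij}\sim\mathrm{Gamma}(\alpha,1)$ and $b_{ij}\sim\mathrm{Gamma}(\beta,1)$ all be independent. Almost surely the weights are regular at all four corners, with $S=\Sigma$ on $J_c$. For NE and SW the orientation of $J_c$ is reversed. Hence Theorem 2 holds for almost every environment, and the arctic curve is*

$$\partial_s\Sigma=\partial_s^2\Sigma=0,\qquad s\in\mathbb R\setminus\{-\alpha,0,\beta\}.$$

*Its four arcs join, as $s\to-\alpha,\,0,\,\beta,\,\pm\infty$ respectively, at*

$$\Big(\tfrac{\Psi_1(\alpha+\beta)}{\Psi_1(\alpha)},1\Big),\quad\Big(0,\tfrac{\Psi_1(\alpha)}{\Psi_1(\alpha)+\Psi_1(\beta)}\Big),\quad\Big(\tfrac{\Psi_1(\alpha+\beta)}{\Psi_1(\beta)},0\Big),\quad\Big(1,\tfrac{\alpha}{\alpha+\beta}\Big).$$

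*At displacement $r$ along the side, the distance from the curve to the side is of order $|r|^3$ near the first three points, and of order $r^2$ near the fourth.*

The cubic contacts occur exactly at the three turning points where [DV] found fluctuations of order $n^{2/3}$. As in [JPS], "arctic curve" means the limiting boundary of the polar regions. We do not determine the limit shape inside it.

## 2. Proof of Theorem 1

For $j,k\ge0$, let $V_{jk}$ be the space of functions of $i\in\mathbb Z$ supported on $0\le i<j+k$. The two equations in (3) define bidiagonal maps $\mathsf A:V_{jk}\to V_{j,k+1}$ and $\mathsf B:V_{jk}\to V_{j+1,k}$. Comparing coefficients, the identity $\mathsf{AB}=\mathsf{BA}$ amounts to

$$\Delta(x)=a(x-e_1-e_2)+b(x-e_1-e_3),\qquad a(x)b(x-e_3)=b(x)a(x-e_2).$$

Both follow from (1). So the functions $\phi_{\pm m}$ exist and are unique.

We claim that the vectors $\phi_m(\cdot,j,k)$ with $-k\le m\le j$, $m\ne0$, form a basis of $V_{jk}$. There are $j+k$ of them, so it suffices to show that they span. This follows by induction from

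$$V_{j+1,0}=\mathsf BV_{j0}+\mathbb R\delta_0,\qquad V_{0,k+1}=\mathsf AV_{0k}+\mathbb R\delta_0,\qquad V_{j+1,k+1}=\mathsf AV_{j+1,k}+\mathsf BV_{j,k+1}.$$

The first two identities hold by triangularity. For the third, a functional $f$ annihilating the right side satisfies $f(i+1)=-a(x)f(i)=b(x)f(i)$ for $0\le i\le j+k$. Since $\Delta>0$, it vanishes.

For $j,k\ge-1$, define $\chi_m(\cdot,j,k)$ to be the functional on $V_{j+1,k+1}$ that extracts the coefficient of $\phi_m$. It is zero if $\phi_m$ is not in the basis. The maps $\mathsf A,\mathsf B$ preserve these coefficients, and their transposes give exactly (2). The boundary values hold by construction.

For uniqueness, (2) gives $\Delta(x)\chi(x)=\chi(x-e_3)-\chi(x-e_2)$, which determines the values at $i=0$. The values for larger $i$ then follow from the second equation of (2) when $m>0$, and from the first when $m<0$.

Finally, for a function $\phi$ on the white vertices of $D_n$,

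$$(K\phi)(\cdot,j,k)=\mathsf A\phi(\cdot,j+1,k)-\mathsf B\phi(\cdot,j,k+1).$$

Apply this to the claimed column $K^{-1}(\cdot,x)$. In every row other than that of $x$, the two terms cancel. In the row of $x$ we get $\sum_m\phi_m(\cdot,j+1,k+1)\chi_m(x)=\delta_i$. ∎

## 3. The linear systems govern the random shuffle

Fix $c$, and write $\mathbf x=(1,0)$, $\mathbf y=(0,1)$, $\mathbf 1=(1,1)$. At the cell $(z,t)$, let $p_t(z)=a/\Delta$ if $c\in\{\mathrm{NW,SE}\}$, and $p_t(z)=b/\Delta$ otherwise.

### 3.1 The growth process

A *down-set* is a set $\gamma\subset\mathbb Z^2$ that is closed under decreasing coordinates. A point $z\notin\gamma$ is *addable* if $z-\mathbf x,z-\mathbf y\in\gamma$. Attach to each $(z,t)$ an independent coin with success probability $p_t(z)$. The *growth process* obtains $\gamma_t$ from $\gamma_{t-1}$ by adding every addable point whose coin succeeds. For constant weights, the next lemma is in [JPS].

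**Lemma 4.** *Start the growth process at time $t$ from $\{z:z\not\ge u\}$. The set of points added by time $t+n$ has the law of the polar region of the diamond $(u+\{0,\dots,n-1\}^2)\times\{t+n\}$.*

*Proof.* By translation we may consider $D_1,D_2,\dots$. Draw a matching of $D_{n-1}$ concentrically in $D_n$. The shuffle [P] treats each cell of $D_n$ as follows.

* Two occupied sides are deleted.
* A single occupied side moves to the opposite side.
* A cell with no occupied side receives the pair NW, SE with probability $a/\Delta$, and the pair NE, SW otherwise.

This maps the dimer measure with urban-renewed weights to the dimer measure of $D_n$ [P]. By [CD, Cor. 5.5], the former is the dimer measure of $D_{n-1}$ with the weights (1).

In this drawing, the near side of the old cell $z$ is the far side of the new cell $z$. Suppose $z$ is in the old polar region or is addable. Each endpoint of its new near side either lies outside $D_{n-1}$ or is covered by the near side of the old cell $z-\mathbf x$ or $z-\mathbf y$. So only the far side of the new cell $z$ can be occupied.

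If $z$ was polar, that side is occupied and moves to the near side. If $z$ was addable, the cell is empty, and it receives its near and far sides with probability $p_n(z)$. In that event the far side blocks the near sides of $z+\mathbf x$ and $z+\mathbf y$. Hence no other cell joins the polar region. ∎

### 3.2 A potential

Let $\chi,\phi$ be any solutions of (2), (3) of type $c$ on $\mathbb Z^3$. Define $H$, up to a constant, by

$$\begin{aligned}H(x)-H(x-e_1)&=-\chi(x)\phi(x+e_2+e_3),\\ H(x)-H(x-e_2)&=\chi(x+e_1)\phi(x+e_3),\\ H(x)-H(x-e_3)&=\chi(x+e_1)\phi(x+e_2).\end{aligned}\tag{4}$$

This is a real-valued version of the circle-centre construction of [KLRR, Af]. We check consistency around each lattice square. By (2) along one route and (3) along the other, both routes give

$$H(x)-H(x-e_1-e_3)=-a(x)\chi(x)\phi(x+e_2),\qquad H(x)-H(x-e_1-e_2)=b(x)\chi(x)\phi(x+e_3).\tag{5}$$

The two routes from $x$ to $x-e_2-e_3$ differ by $\chi(x+e_1)\phi(x)\,[a(x-e_2)+b(x-e_3)-\Delta(x+e_1)]=0$.

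Let $H_{\rm NW},H_{\rm SW},H_{\rm NE},H_{\rm SE}$ be the values of $H$ at $x-e_1-e_3$, $x-e_1-e_2$, $x-e_3$, $x-e_2$. By (4) and (5), the absolute difference between $H(x)$ and each of them is the weight of the corresponding side of the cell $x$, times $|\chi|$ and $|\phi|$ at its endpoints. The signs of these differences are $-\epsilon_2,\ \epsilon_3,\ \epsilon_1\epsilon_2,\ \epsilon_1\epsilon_3$. By the table, the sign is negative for the far side and positive for the other three.

Moreover,

$$\frac{(Z-H_{\rm NW})(Z-H_{\rm SE})}{(Z-H_{\rm SW})(Z-H_{\rm NE})}=-\frac{a(x)}{b(x)}\qquad\text{for both }Z=H(x)\text{ and }Z=H(x-e_1-e_2-e_3).\tag{6}$$

For $Z=H(x)$ this is immediate. For the second value, the differences $H_{\rm NW}-Z$, $H_{\rm SE}-Z$, $H_{\rm SW}-Z$, $H_{\rm NE}-Z$ are

$$\chi(x-e_3)\phi(x-e_1),\quad -a(x-e_2)\chi(x-e_2)\phi(x),\quad \chi(x-e_2)\phi(x-e_1),\quad b(x-e_3)\chi(x-e_3)\phi(x),$$

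and (1) finishes the computation.

Now write $H_t(z)$ for $H(z,t)$. Consider paths in $\mathbb Z^2$ with the following steps, each carrying a positive *flow*.

| step | flow |
|---|---|
| $z+\mathbf x\to z$ | $\mathsf h_t(z)=H_t(z)-H_{t-1}(z-\mathbf y)$ |
| $z\to z+\mathbf y$ | $\mathsf v_t(z)=H_t(z)-H_{t-1}(z-\mathbf x)$ |
| $z+\mathbf x\to z+\mathbf y$ | $\mathsf d_t(z)=H_{t-1}(z)-H_t(z)$ |

By telescoping, the inflow and the outflow at $z$ both equal $\mathsf m_t(z)=H_t(z)-H_{t-1}(z-\mathbf 1)$. Equation (6) becomes

$$\frac{\mathsf d_t(z)\,\mathsf m_t(z)}{\mathsf h_t(z)\,\mathsf v_t(z)}=\frac{p_t(z)}{1-p_t(z)}=\frac{\mathsf d_{t-1}(z-\mathbf 1)\,\mathsf m_{t-1}(z)}{\mathsf h_{t-1}(z-\mathbf x)\,\mathsf v_{t-1}(z-\mathbf y)}.\tag{7}$$

Let $\mathrm b_z,\mathrm w_z$ be the black and white endpoints of the near side of the cell $(z,t)$. By (4) and (5),

$$\mathrm{flow}(z\to z')=|\chi(\mathrm b_z)|\,\mathrm{wt}(\mathrm b_z\mathrm w_{z'})\,|\phi(\mathrm w_{z'})|,\qquad \mathsf m_t(z)=|\chi(\mathrm b_z)|\,\mathrm{wt}(\mathrm b_z\mathrm w_z)\,|\phi(\mathrm w_z)|.\tag{8}$$

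### 3.3 Measures transported by the shuffle

There is a $\sigma$-finite measure $\mu_t$ on bi-infinite paths $\pi$ such that the paths containing $z_0\to\dots\to z_r$ have mass

$$\prod_{l=1}^r\mathrm{flow}(z_{l-1}\to z_l)\Big/\prod_{l=1}^{r-1}\mathsf m_t(z_l).\tag{9}$$

To construct it, weight the unique step from $\{Y<X\}$ to $\{Y\ge X\}$ by its flow. Extend this step forwards and backwards by independent Markov chains with transition probabilities $\mathrm{flow}/\mathsf m_t$. Conservation of flow gives (9). The paths through $z$ have mass $\mathsf m_t(z)$, and given a visit to $z$, the past and the future are independent.

Identify $z$ with the unit square $z+[0,1]^2$. Let $\gamma^-(\pi)$ be the down-set of squares lying entirely on the lower-left side of $\pi$. Let $\gamma^+(\pi)$ also include the squares that $\pi$ crosses diagonally. Let $\nu_t$ be the image of $\mu_t$ under $\gamma^+$.

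**Theorem 5.** *For any positive weights and any solutions $\chi,\phi$ of type $c$, one step of the growth process maps $\nu_{t-1}$ to $\nu_t$. Moreover,*

$$\nu_t(z'\in\gamma,\ z\notin\gamma)=H_t(z)-H_t(z')\qquad\text{for }z'\le z.\tag{10}$$

*Proof.* The boundaries of $\gamma^\pm$ are staircase paths. The boundary of $\gamma^+$ uses the edge $z+\mathbf x\to z$ with mass

$$\mathsf h_t(z)+\mathsf d_t(z-\mathbf y)=H_t(z)-H_t(z-\mathbf y).$$

It uses the edge $z\to z+\mathbf y$ with mass $\mathsf v_t(z)+\mathsf d_t(z-\mathbf x)=H_t(z)-H_t(z-\mathbf x)$. Summing along a monotone path from $z'$ to $z$ gives (10).

Suppose $z$ is addable for $\gamma^-$. Then $\pi$ either takes the steps $z+\mathbf x\to z\to z+\mathbf y$ or crosses the square $z$ diagonally. Switching from the first option to the second leaves $\gamma^-$ and all other such choices unchanged. By (9) and (7), it multiplies the measure by $p_t(z)/(1-p_t(z))$. So, given $\gamma^-$, the set $\gamma^+$ is obtained by one step of the growth process.

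It remains to show that $\gamma^-$ under $\mu_t$ and $\gamma^+$ under $\mu_{t-1}$ have the same distribution.

Both boundary staircases are Markov on edges. Indeed, using a given edge means that $\pi$ visits a specified endpoint of that edge, together with a condition on the one step of $\pi$ on that side of the endpoint. The parts of the staircase before and after the edge are therefore conditionally independent.

Hence each measure is determined by the masses of pairs of consecutive edges. At a vertex $z$ these form a positive $2\times2$ matrix $M$. Rows record the incoming edge and columns the outgoing edge, with horizontal listed first. The two matrices are

$$\frac1{\mathsf m}\binom{\mathsf h}{\mathsf m-\mathsf h}\,(\mathsf m-\mathsf v,\ \mathsf v)+\begin{pmatrix}0&\mathsf d\\0&0\end{pmatrix},\qquad \frac1{\mathsf m'}\binom{\mathsf m'-\mathsf v'}{\mathsf v'}\,(\mathsf h',\ \mathsf m'-\mathsf h')+\begin{pmatrix}0&0\\\mathsf d'&0\end{pmatrix}.$$

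Here unprimed and primed letters denote the quantities on the left and right of (7).

Their row and column sums are edge masses. For $\gamma^-$ under $\mu_t$, the two edges considered above have masses $\mathsf h+\mathsf d=H_{t-1}(z)-H_{t-1}(z-\mathbf y)$ and $\mathsf v+\mathsf d=H_{t-1}(z)-H_{t-1}(z-\mathbf x)$. These agree with the masses for $\gamma^+$ under $\mu_{t-1}$, for every $z$.

By (7), both matrices have cross-ratio $M_{12}M_{21}/(M_{11}M_{22})=1/(1-p_t(z))$. With row and column sums fixed, the cross-ratio is strictly increasing in $M_{12}$. So the matrices are equal. ∎

Now run the process from time $0$ to time $n$, using the same coins for all initial conditions. This coupling is monotone. Write $u\rightsquigarrow v$ if $v\notin\gamma_n$ when $\gamma_0=\{z:z\not\ge u\}$. Decreasing $u$ preserves this relation.

A point $z$ is outside $\gamma_t$ exactly when $z-\mathbf x\notin\gamma_{t-1}$, or $z-\mathbf y\notin\gamma_{t-1}$, or $z\notin\gamma_{t-1}$ and its coin fails. Iterating this shows that, for every $\gamma_0$,

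$$v\notin\gamma_n\iff\text{some }u\in U:=v-\{0,\dots,n\}^2\text{ satisfies }u\notin\gamma_0\text{ and }u\rightsquigarrow v.\tag{11}$$

Integrating against $\nu_0$ and using Theorem 5 gives

$$\max_{u\in U}\ \nu_0(u\notin\gamma)\,\mathbb P(u\rightsquigarrow v)\ \le\ \nu_n(v\notin\gamma)\ \le\ \sum_{u\in U}\nu_0(u\notin\gamma)\,\mathbb P(u\rightsquigarrow v).\tag{12}$$

## 4. Proof of Theorem 2

We compare the growth from a corner with the measures $\nu_t$. This follows the spirit of [JPS] and of two-parameter comparisons in last passage percolation [EJS].

Let $v$ be the given cell and $u^*$ the corner cell. We call the initial and final times $0$ and $n$. This is harmless, since only differences of values of $\ell_s$ occur, and the errors in (R2) are $o(n)$ uniformly within distance $O(n)$ of the origin. By Lemma 4, $Q_n=\mathbb P(u^*\rightsquigarrow v)$. Write $w_u=(v-u)/n$.

**Step 0: geometry.** Let $w\in(0,\infty)^2$. By (R1), $S'(s;w)>0$ near both ends of $J$, so $I(w)<\infty$. Being convex, $I$ is continuous on this quadrant.

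Also by (R1), the maximum

$$\rho(w)=\max_{s\in J}\frac{C'(s)}{A'(s)w_1+B'(s)w_2}$$

is attained. The function $\rho$ is decreasing and homogeneous of degree $-1$, hence continuous. In the quadrant, $F=\{\rho>1\}$ and $\partial F=\{\rho=1\}$. For any $w\in\mathbb R^2$,

$$w\notin F\text{ and }S'(s;w)=0\quad\Longrightarrow\quad w=w(s),\tag{13}$$

because $s$ then minimizes $S'(\cdot;w)$. So every point with $\rho=1$ is of the form $w(s)$.

**Step 1: sizes of the measures.** Use the pair $(\chi^{s},\phi^{\tilde s})$ with $s,\tilde s\in J_0$, and put $\theta=\ell_{\tilde s}-\ell_s$. By (4), increments of $H$ over bounded distances near $x=(z,t)$ are at most $e^{\theta(x)+o(|x|)}$. The first line of (4) gives

$$\mathsf m_t(z)\ge H_t(z)-H_t(z-\mathbf x)=e^{\theta(x)+o(|x|)}.\tag{14}$$

By (10), $\nu_t(z\notin\gamma)=\lim_r[H_t(z)-H_t(z-r\mathbf 1)]$ and $\nu_t(z\in\gamma)=\lim_r[H_t(z+r\mathbf 1)-H_t(z)]$. Since $A$ and $B$ are increasing, summing geometric series gives

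$$\nu_t(z\notin\gamma)=e^{\theta(x)+o(|x|)}\ \text{ if }s<\tilde s,\qquad \nu_t(z\in\gamma)=e^{\theta(x)+o(|x|)}\ \text{ if }s>\tilde s.\tag{15}$$

**Step 2: upper bound.** Take $s_1<s_2$ in $J_0$. The left side of (12) and (15) give, uniformly in $u\in U$,

$$\mathbb P(u\rightsquigarrow v)\le\exp\big(-n[S(s_1;w_u)-S(s_2;w_u)]+o(n)\big).$$

Hence along any subsequence with $w_{u_n}\to w'$,

$$\limsup\tfrac1n\log\mathbb P(u_n\rightsquigarrow v)\le-I(w').\tag{16}$$

By compactness and a union bound, for each compact $E\subset F$ the event

$$\{\exists u\in U:\ w_u\in E,\ u\rightsquigarrow v\}\tag{17}$$

has exponentially small probability.

**Step 3: lower bound for $w\in\overline F$.** Fix $s_1<s_2$ in $J_0$, and let $u_n$ give the largest term on the right of (12). Then

$$\mathbb P(u_n\rightsquigarrow v)\ge\exp\big(-n[S(s_1;w_{u_n})-S(s_2;w_{u_n})]-o(n)\big).$$

By (16), every limit point $w'$ of $w_{u_n}$ satisfies $I(w')\le S(s_1;w')-S(s_2;w')$. So $(s_1,s_2)$ is an interior maximizer in the definition of $I(w')$, and $S'(s_1;w')=S'(s_2;w')=0$.

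Since $B'/A'$ is strictly monotone, these equations have a unique solution $w(s_1,s_2)$, which is continuous in $(s_1,s_2)$. Therefore

$$w_{u_n}\to w(s_1,s_2),\qquad \tfrac1n\log\mathbb P(u_n\rightsquigarrow v)\to-I(w(s_1,s_2)).$$

For small $\varepsilon>0$, the point $(1-\varepsilon)w$ lies in $F$. So $S'(\cdot;(1-\varepsilon)w)$ is negative somewhere and positive near both ends of $J$, and it has two zeros. Choose $s_1,s_2\in J_0$ so close to these zeros that $(1-2\varepsilon)w<w(s_1,s_2)<w$.

Then $u^*\le u_n$ for large $n$, so $Q_n\ge\mathbb P(u_n\rightsquigarrow v)$. Letting $\varepsilon\to0$ and using the continuity of $I$ proves part 1 for $w\in\overline F$.

**Step 4: the unfrozen side.** Fix $s_0\in J$ and $\delta>0$.

*Claim.* With probability exponentially close to one, some $u\in U$ satisfies $u\rightsquigarrow v$ and $S'(s_0;w_u)\le3\delta$.

Choose $w^0$ with $S'(s_0;w^0)=\delta$. Put $z=v-\lfloor nw^0\rfloor$, $R=|w^0|_1+3$, and $L_s(y)=A'(s)y_1+B'(s)y_2$. Choose $s_1<s_2<s_3<s_4$ in $J_0$ so close to $s_0$ that, for all $s\in[s_1,s_4]$ and all $y$,

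$$S'(s;w^0)>0,\qquad |L_s(y)-L_{s_0}(y)|\le\frac{\delta|y|_1}{2R}.$$

Use the pair $(\chi^{s_3},\phi^{s_2})$. Sample $\pi$ from $\mu_0$ conditioned to visit $z$, independently of the coins, and start the growth from $\gamma_0=\gamma^+(\pi)$. Theorem 5, (14) and (15) give

$$\mathbb P(v\in\gamma_n)\le\frac{\nu_n(v\in\gamma)}{\mathsf m_0(z)}\le\exp\big(n[S(s_2;w^0)-S(s_3;w^0)]+o(n)\big),\tag{18}$$

which is exponentially small.

Call a vertex $y$ *bad* if $|y-z|_1\le Rn$ and $L_{s_0}(y-z)\le-\delta n$. By (8), the forward chain from $z$ visits $y$ with probability $G(z,y)\,|\phi^{s_2}(\mathrm w_y)/\phi^{s_2}(\mathrm w_z)|$, where $G$ depends only on the weights. The same expression with $\phi^{s_1}$ is also a probability, so it is at most one. Dividing the two, the probability of visiting a bad $y$ is at most

$$\exp\Big(\int_{s_1}^{s_2}L_s(y-z)\,ds+o(n)\Big)\le e^{-(s_2-s_1)\delta n/2+o(n)}.$$

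For the backward chain, compare $\chi^{s_3}$ with $\chi^{s_4}$. This gives the same bound with $[s_3,s_4]$ in place of $[s_1,s_2]$. So, outside an event of exponentially small probability, $\pi$ has no bad vertex and $v\notin\gamma_n$.

On this event, (11) provides $u\in U\setminus\gamma_0$ with $u\rightsquigarrow v$. Each step of $\pi$ increases $Y-X$ by 1 or 2, so $\pi$ has a vertex $y$ with $|(y_2-y_1)-(u_2-u_1)|\le1$. Since $y-\mathbf 1\in\gamma_0$ and $u\notin\gamma_0$, we have $y_1\le u_1$ or $y_2\le u_2$. Hence $y\le u+\mathbf 1$.

As $y$ and $z$ both lie on $\pi$, for large $n$ we have

$$|y-z|_1=|(y_2-y_1)-(z_2-z_1)|\le|u-z|_1+1\le Rn.$$

Since $y$ is not bad, $L_{s_0}(u-z)\ge-\delta n-O(1)$. Thus

$$S'(s_0;w_u)=S'(s_0;w_z)-L_{s_0}(u-z)/n\le2\delta+o(1),$$

which proves the claim.

Combine the claim with (17). With probability exponentially close to one, there is $u\rightsquigarrow v$ with $w_u$ in

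$$E_\delta=\{w'\in[0,1]^2:\ S'(s_0;w')\le3\delta,\ \operatorname{dist}(w',\mathbb R^2\setminus F)\le\delta\}.$$

In particular these compact sets are nonempty. By (13), they decrease to $\{w(s_0)\}$ as $\delta\downarrow0$. So $w(s_0)\notin F$. Also $w(s_0)\in\overline F$, because $S'(s_0;w(s_0))=0$. Together with Step 0, this proves part 3.

Finally, let $w\notin\overline F$. Then $\rho(w)<1$, and $\rho(w)w=w(s_0)$ for some $s_0$. For small $\delta$, all of $E_\delta$ lies strictly below $w$. For large $n$, the point $u$ above then satisfies $u^*\le u$, so $u^*\rightsquigarrow v$. This proves part 2 and the remaining case of part 1. ∎

**Example.** For constant weights $a=\alpha$, $b=\beta$, take $\phi^s=1/\chi^s=s^{-i}(s-\beta)^j(s+\alpha)^k$. Then $S$ is $\Sigma$ with $\log$ in place of $\Psi_0$. When $\alpha=\beta$, the curve is $(2\eta-1)^2=4\xi(1-\xi)$, the arctic circle.

## 5. Proof of Theorem 3

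We construct the solutions required by (R2) by adding a fourth direction to the flow (1). They are three-dimensional analogues of the stationary polymer partition functions of [S]. The invariance of Gamma laws under braid moves used below appears in [Ch].

### 5.1 Gamma variables on words

We use the following result of Berenstein, Fomin and Zelevinsky [BFZ, §2].

> Reverse the word $12\cdots M$ by a sequence of adjacent swaps $pq\to qp$ with $p<q$. Call a set a *chamber* if it is the set of letters in a prefix of one of the words that occur. Every positive function on the chambers extends to a positive function $\tau$ on all subsets of $\{1,\dots,M\}$ such that
> $$\tau(Lq)\,\tau(Lpr)=\tau(Lp)\,\tau(Lqr)+\tau(Lr)\,\tau(Lpq)$$
> whenever $p<q<r$ lie outside $L$. Here $Lp=L\cup\{p\}$.

Fix $s\notin\{-\alpha,0,\beta\}$. Give four letters the parameters $\sigma_1=-\alpha$, $\sigma_2=0$, $\sigma_3=\beta$, $\sigma_4=s$, and write $p\prec q$ if $\sigma_p<\sigma_q$.

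Consider words with $N$ copies of each letter. A *swap* replaces adjacent letters $pq$ by $qp$, where $p\prec q$. Its *position* is the vector $\mathbf n\in\{0,\dots,N\}^4$ counting the letters to its left. Let $E_p$ be the unit vectors of $\mathbb Z^4$. For a positive function $\tau$ on $\{0,\dots,N\}^4$, put

$$g_{pq}(\mathbf n)=g_{qp}(\mathbf n)=\frac{\tau(\mathbf n)\,\tau(\mathbf n+E_p+E_q)}{\tau(\mathbf n+E_p)\,\tau(\mathbf n+E_q)}.$$

Directly from this definition,

$$g_{pq}(\mathbf n+E_r)/g_{pq}(\mathbf n)\quad\text{is symmetric in the distinct letters }p,q,r.\tag{19}$$

**Lemma 6.** *There is a random positive $\tau$ with two properties.*

1. *$g_{pr}(\mathbf n)=g_{pq}(\mathbf n)+g_{qr}(\mathbf n)$ whenever $p\prec q\prec r$.*
2. *For any sequence of successive swaps starting from any word, the corresponding variables $g_{pq}(\mathbf n)$ are independent, with laws $\mathrm{Gamma}(\sigma_q-\sigma_p,1)$.*

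*Proof.* Call a sequence of swaps *full* if it leads from the $\prec$-increasing word to the $\prec$-decreasing word. Fix one, and assign independent Gamma variables with the stated laws to its swaps.

Number the $4N$ letters in their initial order. Complete the sequence to a reversal of $1\cdots4N$, assigning the value $1$ to the additional swaps. Set $\tau=1$ on the initial prefixes. A swap of $p,q$ with prefix set $L$ creates exactly one new chamber, namely $Lq$. Define $\tau(Lq)$ so that $\tau(L)\tau(Lpq)/(\tau(Lp)\tau(Lq))$ is the assigned value.

Extend $\tau$ by the quoted result. Identify $\mathbf n$ with the set consisting of the first $n_p$ copies of each letter $p$. The three-term relation is then property 1, and property 2 holds for the chosen sequence.

Full sequences are the reduced words of one permutation, so any two are connected by commutation and braid moves. A commutation only reorders the variables. A braid move involves letters $p\prec q\prec r$. By property 1 and (19), it exchanges the triple

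$$(G_1,G_2,G_3)=\big(g_{pq}(\mathbf n),\ g_{qr}(\mathbf n),\ g_{pr}(\mathbf n+E_q)\big)$$

with

$$\big(g_{pq}(\mathbf n+E_r),\ g_{qr}(\mathbf n+E_p),\ g_{pr}(\mathbf n)\big)=\Big(\frac{G_1G_3}{G_1+G_2},\ \frac{G_2G_3}{G_1+G_2},\ G_1+G_2\Big).$$

This involution preserves the product Gamma law. Indeed, under that law $G_1/(G_1+G_2)$, $G_1+G_2$ and $G_3$ are independent, and the last two have the same distribution. So property 2 holds for all full sequences. Every sequence of swaps is part of a full one. ∎

### 5.2 Verification of (R2)

Restrict to $n_4=0$, and identify $E_1=-e_3$, $E_2=e_1$, $E_3=-e_2$. Define

$$a=g_{12},\qquad b=g_{23},\qquad \chi(\mathbf n)=\frac{\tau(\mathbf n+E_4)}{\tau(\mathbf n)}\prod_{p=1}^3\operatorname{sgn}(s-\sigma_p)^{n_p}.$$

Then $\Delta=g_{13}$, and (19) is the flow (1). Also

$$\chi(\mathbf n+E_p)/\chi(\mathbf n)=\operatorname{sgn}(s-\sigma_p)\,g_{p4}(\mathbf n).$$

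For $p<q\le3$, property 1 gives $\chi(\mathbf n+E_p)-\chi(\mathbf n+E_q)=g_{pq}(\mathbf n)\chi(\mathbf n)$, in each of the three possible positions of $s$ relative to $\sigma_p,\sigma_q$. For $(p,q)=(1,2)$ and $(2,3)$ this is (2).

We need two independence statements.

*Along a coordinate line.* Pass one letter 4 through a block of letters $p$. Property 2 shows that the variables $g_{p4}$ along any line in direction $E_p$ are i.i.d. $\mathrm{Gamma}(|s-\sigma_p|,1)$.

*On the level $n_1+n_3=N-1$.* Start from the word $1^N2^N3^N4^N$ and perform $N$ rounds of the following moves.

1. Take the last 1 to the left of the block $2^N$. Move it right, past any 3's and then through the block.
2. Take the first 3 to the right of the block. Move it left, past any 1's and then through the block.

In round $l=0,\dots,N-1$, the passages through the block use $g_{12}$ and $g_{23}$ at $(N-1-l,n_2,l,0)$ for all $0\le n_2<N$. So on this level, $a$ and $b$ are independent fields with the required laws.

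Place the origin on this level, near the centre of the box, and normalize $\chi(0)=1$. Each value of $a$, $b$ or $|\chi|$ is a product of boundedly many Gamma variables and their inverses. So their logarithms are tight as $N\to\infty$. Take a subsequential limit in law.

The limit is a field on $\mathbb Z^3$ that satisfies (1), (2) and both independence statements. Since one level determines the flow, $(a,b)$ has the law of our environment. For $s\in J_c$, the function $\chi$ has type $c$.

Now $\log|\chi(x)|$ is a sum of three sums, each along a coordinate line. Each of these has i.i.d. terms with some finite exponential moment, and $\mathbb E\log\mathrm{Gamma}(\theta,1)=\Psi_0(\theta)$. Chernoff's bound and the Borel–Cantelli lemma give, almost surely,

$$\log|\chi(x)|=i\,\Psi_0(|s|)-j\,\Psi_0(|s-\beta|)-k\,\Psi_0(|s+\alpha|)+o(|x|).\tag{20}$$

By disintegration, such a solution $\chi^s$ exists for almost every environment.

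To obtain $\phi^s$, put $\tilde a(x)=a(-x-e_2)$ and $\tilde b(x)=b(-x-e_3)$. Then $\tilde a(x)+\tilde b(x)=\Delta(e_1-x)$, and $(\tilde a,\tilde b)$ satisfies (1). On the level $j+k=-1$ it consists of independent Gamma variables with shapes $\alpha$ and $\beta$. So it almost surely has a solution $\tilde\chi$ of (2), of type $c$, satisfying (20). Then $\phi^s(y)=\tilde\chi(-y)$ solves (3), has type $c$, and has the opposite growth rates.

Taking a countable dense set of values of $s$ proves (R2) with $S=\Sigma$.

### 5.3 Verification of (R1)

We have $\Psi_1(s)=\sum_{m\ge0}(s+m)^{-2}$. It is decreasing, and Cauchy–Schwarz gives $(\log\Psi_1)''>0$. Hence $\Psi_1(s+\theta)/\Psi_1(s)$ has positive derivative for $\theta>0$.

Rewriting (20) in corner coordinates gives the following table. For SW the derivatives are taken with respect to $-s$.

| | $A'$ | $B'$ | $C'$ |
|---|---|---|---|
| SW, $0<s<\beta$ | $\Psi_1(s)$ | $\Psi_1(\beta-s)+\Psi_1(s+\alpha)$ | $\Psi_1(s+\alpha)$ |
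| SE, $s>\beta$ | $\Psi_1(s)$ | $\Psi_1(s-\beta)-\Psi_1(s+\alpha)$ | $\Psi_1(s)-\Psi_1(s+\alpha)$ |

All entries are positive. The ratio $B'/A'$ is a sum of two terms, both with positive $s$-derivative for SW and both with negative $s$-derivative for SE. At the finite endpoints, $A'+B'\to\infty$ while $C'$ stays bounded. As $s\to\infty$, $C'/A'\to0$.

The northern corners follow from the symmetry $(s,\alpha,\beta,\eta)\mapsto(-s,\beta,\alpha,1-\eta)$ of $\Sigma$. This proves (R1).

### 5.4 The contact points

Let $d$ be the distance to a side and $y$ the coordinate along it. Write the line $\partial_s\Sigma=0$ as $y=y_0(s)+d\,T(s)$. Its envelope is

$$d=-y_0'/T',\qquad y=y_0-y_0'\,T/T'.\tag{21}$$

For the west side take $\varepsilon=s$, and for the south side take $\varepsilon=s-\beta$. In these two cases, respectively,

$$y_0=\frac{\Psi_1(s+\alpha)}{\Psi_1(s+\alpha)+\Psi_1(\beta-s)},\qquad y_0=\frac{\Psi_1(s+\alpha)}{\Psi_1(s)}.$$

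Each is smooth across $\varepsilon=0$, with nonzero derivative. In both cases $T\sim\kappa\operatorname{sgn}(\varepsilon)\varepsilon^{-2}$ and $T'\sim-2\kappa|\varepsilon|^{-3}$ for some constant $\kappa\ne0$. By (21),

$$d\asymp|\varepsilon|^3,\qquad y-y_0|_{\varepsilon=0}\sim\tfrac32\,y_0'|_{\varepsilon=0}\;\varepsilon.$$

This gives the west and south points, with cubic contact. The north point follows by symmetry.

For the east side, $y_0=C'/B'$ and $T=-A'/B'$, taken from the SE row. The asymptotic expansion of $\Psi_1$ can be differentiated term by term. As $s\to\infty$ it gives

$$y_0=\frac{\alpha}{\alpha+\beta}\Big(1-\frac\beta s+O(s^{-2})\Big),\qquad T=-\frac{s}{\alpha+\beta}+O(1).$$

By (21),

$$1-\xi\sim\frac{\alpha\beta}{s^2},\qquad \eta-\frac{\alpha}{\alpha+\beta}\sim-\frac{2\alpha\beta}{(\alpha+\beta)s}.$$

The limit $s\to-\infty$ is symmetric. So the contact at the east side is quadratic. ∎
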